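\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathb<b C}
\renewcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\VV}{\mathcal V}
\newcommand{\FF}{\mathcal F}
\newcommand{\JJ}{\mathcal J}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ve}{\varepsilon}
\newcommand{\Spin}{\mathit{Spin}}
\newcommand{\Qf}{Q_{\rm free}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

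\title{The $D0$--$D8$ Bound States and the $E_8$ Gauge Multiplet:\\
a Proof for all $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the supersymmetric $\mathrm O(N)$ matrix quantum mechanics of $N$
$D0$--branes near an orientifold plane with eight $D8$--branes. The
Ho\v rava--Witten description of the heterotic string requires its
normalizable zero energy states to form the representation $\mathbf{120}$ of
$\Spin(16)$ for even $N$ and the representation $\mathbf{128}$ for odd $N$.
These are the two summands of the Lie algebra of $E_8$. We prove this
prediction for every $N$, by comparing the weak and strong coupling limits
of a deformed supercharge.
\end{abstract}

\section{Introduction}

The slow motion of $D0$--branes is governed by supersymmetric matrix
Hamiltonians
\[
H=-\Delta+V+H_F ,
\]
where $V$ is a quartic potential and $H_F$ is a matrix potential of linear
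growth. The branes can separate along valleys of $V$ at no cost in energy. A
normalizable solution of $H\Psi=0$ therefore lies at the bottom of the
continuous spectrum, where Fredholm theory does not apply. M-theory makes
sharp predictions for these threshold bound states, since its massless
fields must be built from them. There are three basic cases: the graviton
multiplet in eleven dimensions, the tensor multiplet on the five-brane, and
the $E_8$ gauge multiplet on a boundary of space-time \cite{HW}.

The graviton corresponds to the $\mathrm{SU}(N)$ model of \cite{dWHN,BFSS}.
The index for $N=2$ was computed in \cite{Yi,SS}, and existence and
uniqueness for all $N$ is the result of the recent preprint \cite{OAI}. The
tensor multiplet corresponds to the $D0$--$D4$ system. For one brane of each
kind, Erd\H os, Hasler and Solovej \cite{EHS} proved existence by making the
deformation method of Porrati and Rozenberg \cite{PR} rigorous.

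This paper settles the third case. The model has gauge group $\mathrm O(N)$,
eight supercharges and a global symmetry $\Spin(8)\times\Spin(16)$
\cite{DF,BSS}. The group $E_8$ does not enter its definition. Duality
requires that the bound states reproduce the decomposition
\[
\mathfrak e_8=\mathbf{120}\oplus\mathbf{128},
\]
with the adjoint representation of $\Spin(16)$ at every even $N$ and a
half-spin representation at every odd $N$. This prediction was formulated
and examined by Kachru and Silverstein \cite{KS} and by Lowe \cite{Lowe}.
Motl, Neitzke and Sheikh-Jabbari \cite{MNS} found states with these quantum
numbers in the weakly coupled plane wave deformation of the model. Hwang,
Kim, Kim and Park \cite{HKKP} found the corresponding characters, for small
$N$, in a contour integral formula for a twisted index. These computations
do not determine the $L^2$ kernel of the undeformed Hamiltonian, and we know
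of no earlier proof of the prediction.

We deform one complex supercharge by a quadratic function, which gives a
variant of the plane wave models \cite{BMN,MNS}. The index of the deformed
operator does not depend on the coupling. At weak coupling it is a sum over
classical vacua. At strong coupling it counts free clusters, each in a bound
state of an undeformed subsystem. The idea of such a comparison goes back to
\cite{PR,KSm}, and the expansion along a valley to \cite{SS,FGHHY}.

Three features of the present model need attention. First, the sixteen extra
flavors of fermions do not occur in the supercharges and act only through the
gauge constraint. Second, a cluster can leave the orientifold plane along a
valley of dimension one. There is no Hardy inequality in such a valley, and
the limit problem acquires a boundary condition which is not known in
advance. Third, the states we look for do not appear at the leading order of
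the index. We show that symmetry leaves two possible boundary conditions, and
that the first four terms of the index fix both the boundary condition and
all bound states.

The result of \cite{OAI} is not used. It reappears as a by-product, and we
claim no novelty for it or for the part of the analysis that concerns only
the $\mathrm{SU}(N)$ model.

Section 2 defines the model. Section 3 states the result and derives it from
four propositions, which are proved in Section 4. The Appendix contains the
complex form of the supercharges.

\section{The model}

Since the proof passes through subsystems, we define the model for a general
symmetric pair. Let $\fu=\fk\oplus\fp$ be a compact Lie algebra with an
invariant inner product, split into the $+1$ and $-1$ eigenspaces of an
orthogonal involutive automorphism. The physical case is $\fu=\fu(N)$ with
complex conjugation. Then $\fk=\mathfrak{so}(N)$, and $\fp$ consists of the
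imaginary symmetric matrices. The bosonic coordinates are
\[
x=(x^1,\dots,x^8,x^9)\in X=\fp^8\oplus\fk ,\qquad \phi:=x^9 .
\]

Let $\Gamma^1,\dots,\Gamma^9$ be real symmetric $16\times16$ gamma matrices
with $\Gamma^9=\Gamma^1\cdots\Gamma^8$, and let $S^\pm$ be the eigenspaces of
$\Gamma^9$. The fermions are self-adjoint Clifford generators
\[
\Theta(v),\qquad v\in\VV=(S^-\otimes\fp)\oplus(S^+\otimes\fk),\qquad
\Theta(v)^2=|v|^2 .
\]
We realize their irreducible module $\FF$ as the exterior algebra of $\VV$
for the complex structure $\Gamma^7\Gamma^8\Gamma^9$. In this way
$\mathrm O(N)$ acts on $\FF$. For an antisymmetric operator $A$ on $\VV$ put
\[
s(A)=\tfrac14\sum_k\Theta(Av_k)\Theta(v_k),
\]
where $v_k$ is an orthonormal basis. If $A$ is invertible, then $2is(A)$ has
the simple lowest eigenvalue $-\frac12\tr|A|$.

The group $\Spin(8)$ acts on $X$, $\VV$ and $\FF$. We call a state even or
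odd according to its degree in $\FF$. The subgroup $\Spin(6)$ of the first
six directions fixes the vector of degree zero, so this grading is the action
of a rotation by $2\pi$.

The $D8$--branes contribute $16N$ further Clifford generators $\chi_{iA}$,
with $i\le N$ and $A\le16$. Their module
\[
E_N=\Lambda(\C^N\otimes\C^8)
\]
carries the natural action $\rho$ of $\mathrm O(N)$ and a commuting action of
$\Spin(16)$. In general, let $K$ be a compact connected group with Lie
algebra $\fk$ acting on $\fu$, and let $\rho$ be a unitary representation of
$K$ on a finite dimensional space $E$. The Hilbert space is
\[
\HH=\bigl(L^2(X)\otimes\FF\otimes E\bigr)^K .
\]

For a unit vector $\ve\in S^+$ and a coupling $g>0$ the supercharge is
\begin{equation}\label{Q}
Q_\ve=-i\sum_e\Theta(\Gamma(e)\ve)\,\partial_e
+g\sum_{I<J}\Theta\bigl(\Gamma^I\Gamma^J\ve\otimes[x^I,x^J]\bigr).
\end{equation}
Here $e$ runs over an orthonormal basis of $X$, and
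$\Gamma(e)\ve=\sum_I\Gamma^I\ve\otimes e^I$. Put
\[
V=\sum_{I<J}|[x^I,x^J]|^2,\quad M(x)=\sum_I\Gamma^I\otimes\ad x^I,\quad
G(\eta)=-\partial_{[\eta,x]}+s(\ad\eta).
\]
The supersymmetry algebra \cite{DF,BSS} reads
\begin{equation}\label{alg}
Q_\ve^2=-\Delta+g^2V+2ig\,s(M(x))-2ig\,G(\phi).
\end{equation}
It is obtained from the algebra of the model with sixteen supercharges and
gauge algebra $\fu$ \cite{dWHN} by keeping the variables in $X$ and $\VV$. On
$\HH$ we have $G=-\rho$. Hence, for every $\ve$,
\[
H:=Q_\ve^2=-\Delta+g^2V+2ig\,s(M(x))+2ig\,\rho(\phi).
\]

The operators $Q_\ve$ and $H$ are essentially self-adjoint on the invariant
functions in $C_0^\infty$ \cite{Ch}. We write $Q$ for $Q_\ve$. A dilation
turns $Q$ at coupling $g$ into $g^{1/3}$ times $Q$ at coupling $1$. For a real
function $f$, the commutator $[Q,f]$ has pointwise norm $|\nabla f|$. On
$\HH$ we have the basic estimate
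\begin{equation}\label{basic}
\|\nabla\Psi\|^2+g^2\|V^{1/2}\Psi\|^2\le\|Q\Psi\|^2+Cg\,\||x|^{1/2}\Psi\|^2 .
\end{equation}

The center of $\fu$ describes free motion. After it is removed, all models
below are products of two kinds of \emph{blocks}.
\begin{itemize}
\item The \emph{wall block} of size $n$ has $\fu=\mathfrak{su}(n)$,
$K=\mathrm{SO}(n)$ and $E=E_n$. We denote its kernel by $\KK_n$.
\item The \emph{bulk block} of size $m$ has
$\fu=\mathfrak{su}(m)\oplus\mathfrak{su}(m)$, with the involution exchanging
the summands, $K=\mathrm{SU}(m)$ and $E=\C$. This is the model of
\cite{BFSS}. We denote its kernel by $\BB_m$.
\end{itemize}
In a product the supercharges of the factors anticommute, so their squares
add. The physical bound states of $N$ $D0$--branes, without their center of
mass, are the $\mathrm O(N)$--invariant elements of $\KK_N$.

\section{Result and outline of the proof}

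Let $\mathbf{120}$ be the adjoint representation of $\Spin(16)$, and let
$\mathbf{128}$ and $\mathbf{128}'$ be the parts of $E_1$ of even and odd
degree.

\begin{theorem}\label{main}
For every $N\ge1$, the normalizable $\mathrm O(N)$--invariant zero energy
states are invariant under $\Spin(8)$. As a representation of $\Spin(16)$,
\[
\KK_N^{\mathrm O(N)}\cong
\begin{cases}\mathbf{120},& N\text{ even},\\ \mathbf{128},& N\text{ odd}.
\end{cases}
\]
\end{theorem}

\noindent{\bf Remark.} The eight fermions of the center of mass multiply each
bound state by the sixteen polarizations of a vector multiplet in ten
dimensions. The theorem thus gives exactly the predicted spectrum.

\medskip
The models with fewer $D8$--branes are covered as well.

\begin{corollary}
Replace $E_N$ by $\Lambda(\C^N\otimes\C^f)$ with $1\le f\le7$. The
$\mathrm O(N)$--invariant zero energy states form a half-spin representation
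of $\Spin(2f)$ for $N=1$, the vector representation for $(N,f)=(2,7)$, and a
singlet for $(N,f)=(2,6)$. There are none in the other cases.
\end{corollary}

Indeed, $\Lambda(\C^N\otimes\C^f)$ is the subspace of $E_N$ on which the last
$8-f$ weights of $\Spin(16)$ equal $-N/2$, and one reads off these weight
spaces from Theorem \ref{main}. The resulting states are those required for
the enhancement of $\mathrm{SO}(2f)\times\mathrm U(1)$ to the exceptional
group of rank $f+1$ \cite{Sei}.

\medskip
The first step towards Theorem \ref{main} is an analogue of the invariance
theorems of \cite{SSinv,HH}.

\begin{proposition}\label{inv}
The spaces $\KK_n$ and $\BB_m$ consist of $\Spin(8)$--invariant states. In
particular, they are even.
\end{proposition}

Next we deform the model with $\fu=\fu(N)$, $K=\mathrm{SO}(N)$ and $E=E_N$,
which includes the center of mass. Let $Z_a=x^{2a-1}+ix^{2a}\in\fp\otimes\C$
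for $a=1,\dots,4$. Let $J_a$ be the generator of $\Spin(8)$ under which the
coordinates of $Z_a$ have weight one. Choose orthonormal
$\ve_1,\ve_2\in S^+$ with $\Gamma^{2a-1}\Gamma^{2a}\ve_1=\ve_2$ for all $a$.
From now on $Q=Q_{\ve_1}$, and we put
\[
D=\tfrac12(Q_{\ve_1}-iQ_{\ve_2}),\qquad D_w=e^{-w}De^w,\qquad
Q_w=D_w+D_w^\dagger ,
\]
where
\begin{equation}\label{w}
w=\tfrac12\bigl(|Z_1|^2+|Z_2|^2+|Z_3|^2-3|Z_4|^2\bigr)-|\phi|^2 .
\end{equation}
The odd operator $Q_w$ commutes with $\Spin(16)$ and with
\[
J=J_1+J_2+J_3-3J_4 ,
\]
whose eigenvalues are integers.

\begin{proposition}\label{conf}
There is a constant $C$, depending only on $N$, such that
\begin{equation}\label{confine}
Q_w^2+2J\ge\tfrac12(H+|x|^2)-C(1+g^{-2})\qquad\text{for all }g>0 .
\end{equation}
On each eigenspace of $J$ the operator $Q_w$ has compact resolvent. Its
index, as a virtual representation of $\Spin(16)$, is independent of $g$.
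\end{proposition}

Let $I_N(t)=\sum_kt^k\operatorname{ind}(Q_w|_{J=k})$, and set $I_0=2$. For a
series with integer coefficients we write
\[
\Exp\Bigl(\sum f_{nk}q^nt^k\Bigr)=\prod(1-q^nt^k)^{-f_{nk}} .
\]
This is the graded character of the graded symmetric algebra on a space with
graded character $\sum f_{nk}q^nt^k$. The next two propositions compute the
index as $g\to\infty$ and as $g\to0$.

\begin{proposition}\label{strong}
The spaces $\KK_n$ and $\BB_m$ are finite dimensional. There are integers
$\nu_m^\pm\ge0$ with $\nu_m^++\nu_m^-=\dim\BB_m$ such that
\[
\sum_{N\ge0}I_Nq^N=\Exp\Bigl(\sum_{m\ge1}b_mq^{2m}\Bigr)
\Bigl(2+t^3\sum_{n\ge1}\KK_nq^n\Bigr)+O(t^4),
\]
where
\[
b_m=\frac{\nu_m^+(1+3t^4)-\nu_m^-(3t^2+t^6)}{(1-t)^3(1-t^3)} .
\]
\end{proposition}

The proof is the main analytic part of the paper. We show that states of
bounded energy converge to wave functions of free clusters, and that no
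probability is lost at intermediate distances. The numbers $\nu_m^\pm$ are
the multiplicities of the two possible boundary conditions at the
orientifold plane.

\begin{proposition}\label{weak}
Let $\mathcal R_n=2\cdot\mathbf{120}$ for even $n$ and
$\mathcal R_n=\mathbf{128}+\mathbf{128}'$ for odd $n$. Then
\[
\sum_{N\ge0}I_Nq^N=
\Exp\Bigl(\sum_{m\ge1}\bigl((1-t)^{-3}+t^3\bigr)q^{2m}\Bigr)
\Bigl(2+t^3\sum_{n\ge1}\mathcal R_nq^n\Bigr)+O(t^4).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Comparing the two formulas modulo $t^3$ gives $b_m=(1-t)^{-3}+O(t^3)$. Hence
$\nu_m^+=1$ and $\nu_m^-=0$. The two factors $\Exp(\cdots)$ then agree modulo
$t^4$, and therefore $\KK_N\cong\mathcal R_N$.

For odd $N$, the group $\mathrm O(N)$ is generated by $\mathrm{SO}(N)$ and
$-1$. The latter acts by the parity of the degree in $E_N$, which is the
parity of the sum of the $\Spin(16)$ weights. This selects $\mathbf{128}$.
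For even $N$ consider
\begin{equation}\label{chi}
\chi_*=\chi_{11}\chi_{21}\cdots\chi_{N1}.
\end{equation}
This invertible operator on $E_N$ commutes with $Q$ and $\mathrm{SO}(N)$, and
it anticommutes with a reflection in $\mathrm O(N)$. The two eigenspaces of
the reflection in $\KK_N$ thus have equal dimension, and each is a copy of
$\mathbf{120}$. Invariance under $\Spin(8)$ is Proposition \ref{inv}.
\end{proof}

\noindent{\bf Remark.} The equalities $\nu_m^+=1$, $\nu_m^-=0$ contain the
statement $\dim\BB_m=1$ of \cite{OAI}. They also determine which half of the
graviton multiplet vanishes at the orientifold plane; see \eqref{bc}.

\section{Proofs}

\subsection{Proof of Proposition \ref{inv}}

Let $\theta_R(x)=\theta(|x|/R)$, where $\theta$ is a smooth cutoff equal to
one near zero. Call a differential operator $O$ \emph{null} if
$\langle\theta_R\Psi',O\Psi\rangle\to0$ as $R\to\infty$ for all
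$\Psi,\Psi'\in\ker H$. Let $A$ be a matrix function linear in $x$. Then
$\{Q,A\}$ is null, because
\[
\langle\theta_R\Psi',\{Q,A\}\Psi\rangle=\langle[Q,\theta_R]\Psi',A\Psi\rangle
\]
and $|x||\nabla\theta_R|$ is bounded and tends to zero pointwise.

Write the generators of $\Spin(8)$ as $\ell+s_\fp+s_\fk$. Here $\ell$ is the
orbital part, and the other two terms act on the fermions from $\fp$ and from
$\fk$. Let $W_a=-\langle\phi,[x^{2a-1},x^{2a}]\rangle$, and extend
$J_a\mapsto W_a$ to an equivariant linear map $\mathsf W$ on
$\mathfrak{so}(8)$.

For any quadratic $w$, the part of $Q_w^2$ linear in $w$ has the form
$\{Q,A\}$. We use formula \eqref{square} of the Appendix with three choices
of $(m_1,\dots,m_4;m_0)$, namely $(1,-1,0,0;0)$, $(1,1,1,1;0)$ and
$(0,0,0,0;1)$. By the weights listed there, it shows in turn that each of the
equivariant maps
\[
O_1=\ell+2s_\fp-2g\mathsf W,\qquad O_2=\ell-2s_\fp-2g\mathsf W,\qquad
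O_3=s_\fk+2g\mathsf W
\]
is null on a nonzero element of $\mathfrak{so}(8)$. The elements on which
such a map is null form an invariant subspace. Since $\mathfrak{so}(8)$ is
simple, all three maps are null everywhere. So is
\[
\tfrac34O_1+\tfrac14O_2+O_3=\ell+s_\fp+s_\fk .
\]
On each isotypic component of $\ker H$ the generators are bounded, and we
have shown that their matrix elements vanish. \qed

\subsection{Proof of Proposition \ref{conf}}

For the function \eqref{w}, formula \eqref{square} gives
\begin{equation}\label{Hprime}
Q_w^2+2J=H+|\nabla w|^2-16gW_4+B
\end{equation}
with a constant matrix $B$. We have $|\nabla w|\ge|x|$. For \eqref{confine}
it is thus enough to show that, for each $\kappa>0$,
\begin{equation}\label{myers}
|\langle\Psi,gW_4\Psi\rangle|\le C\kappa\bigl(\|Q\Psi\|^2+\||x|\Psi\|^2\bigr)
+C_\kappa(1+g^{-2})\|\Psi\|^2 .
\end{equation}

Let $v(\phi)$ be a smooth invariant function, and deform $D$ by $v$. The part
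of $Q_v^2$ linear in $v$ is the anticommutator of $Q$ with a matrix of norm
$|\nabla v|$. By \eqref{D} it equals
$-2g\sum_a\langle\nabla v,[x^{2a-1},x^{2a}]\rangle$ plus a matrix of size
$O(|\nabla^2v|)$. We average over the rotations which reverse the orientation
of an even number of the first three planes. This gives
\begin{equation}\label{virial}
\bigl|\bigl\langle\Psi,g\langle\nabla v,[x^7,x^8]\rangle\Psi\bigr\rangle\bigr|
\le\|Q\Psi\|\,\||\nabla v|\Psi\|+C\|\nabla^2v\|_\infty\|\Psi\|^2 .
\end{equation}

Fix $\phi_0\in\fk$ with $|\phi_0|\le1$. Choose an odd
$f\in C_0^\infty(\R)$ which is identically $\lambda$ near each eigenvalue
$\lambda$ of $\phi_0/i$. For $r>0$ put $\bar\phi=irf(\phi/ir)\in\fk$. Then
$\phi-\bar\phi=\nabla v$ for an invariant function $v$ whose Hessian is
bounded independently of $r$.

Suppose that on the support of $\Psi$ we have $|x|\le r$ and $\phi/r$ lies in
a small neighborhood of the orbit of $\phi_0$. Then
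$|\nabla v|\le\kappa r$ there. In an eigenbasis of $\phi$, the expression
$\langle\bar\phi,[x^7,x^8]\rangle=\langle[\bar\phi,x^7],x^8\rangle$ involves
only matrix entries between eigenvalues at distance at least $cr$. Such
entries are $O(V^{1/2}/r)$, so the expression is $O(V/r)$. By \eqref{virial}
and \eqref{basic},
\[
|\langle\Psi,gW_4\Psi\rangle|\le\kappa r\|Q\Psi\|\|\Psi\|+C_\kappa\|\Psi\|^2
+\frac{C_\kappa}{gr}\|Q\Psi\|^2 .
\]

Finitely many such neighborhoods cover the unit ball of $\fk$, so $C_\kappa$
can be chosen independent of $\phi_0$. Put $r_0=(1+g^{-1})C_\kappa/\kappa$.
Take an invariant quadratic partition of unity subordinate to the ball of
radius $r_0$ and the dyadic shells outside it, and refine it by this cover.
Its localization error is bounded by a constant depending on $\kappa$.
Summing over the pieces gives \eqref{myers}.

On an eigenspace of $J$, \eqref{confine} and \eqref{basic} show that the
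graph norm of $Q_w$ is equivalent to
\[
\|\Psi\|+\|\nabla\Psi\|+\||x|\Psi\|+\|V^{1/2}\Psi\| .
\]
So the resolvent is compact. As an operator from this fixed space to $\HH$,
$Q_w$ is Fredholm and continuous in $g$. Hence its index is constant. \qed

\subsection{Proof of Proposition \ref{strong}}

\noindent{\it Step 1. The valleys.}
Consider a block, or the model $\fu(N)$. Let $c\in X$ satisfy $V(c)=0$. Let
$\fl\subset\fu$ be its centralizer and $L\subset K$ its stabilizer.

For $\fu(N)$ or a wall block, the joint eigenvalues of the $c^I/i$ form a
subset of $\R^9$ which is symmetric about the \emph{wall}
$\R^8\times\{0\}$. An eigenvalue on the wall is a \emph{wall cluster}. An
eigenvalue with positive last coordinate is a \emph{bulk cluster}. The size
of a cluster is its multiplicity. In a bulk block there is no wall, and all
clusters are bulk clusters.

The algebra $\fl$ is the sum of its center $\fz$ and of one block for each
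cluster. Let $\KK_\fl$ be the tensor product of the kernels of these blocks.
The splitting $\fu=\fl\oplus\fl^\perp$ gives
\[
\fk=\fk_\fl\oplus\fk_\perp,\qquad X=X_\fl\oplus X_\perp,\qquad
\FF=\FF_\fl\otimes\FF_\perp .
\]
Also $E=E_\fl\otimes E_\perp$, where $E_\fl$ belongs to the $\chi$'s of the
wall clusters and $E_\perp$ to those of the bulk clusters.

The positions of the clusters range over a convex cone in $X_\fz$ from which
subspaces of codimension at least eight are removed. This set
$\widetilde S$ is simply connected. Its image $S$ in $X/K$ is a quotient by
permutations of equal clusters, and we call it a \emph{stratum}. There are
finitely many strata.

For $z\in\widetilde S$ let $\xi_z\in\FF_\perp\otimes E_\perp$ be the
normalized ground state of $2is(M(z))+2i\rho(z^9)$. It is unique up to a
phase. The spaces
\[
\mathcal E_z=\FF_\fz\otimes(\KK_\fl\otimes\C\xi_z)^L
\]
form a bundle over $S$. We shall see that the phases can be chosen so that
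$\langle\xi_z,d\xi_z\rangle=0$. In this \emph{parallel} frame, let $\Qf$ be
the constant coefficient operator \eqref{Q} of the abelian algebra $\fz$.

\medskip
\noindent{\it Step 2. Reduction near a valley.}
Put $T=[\fk,c]$, and let $Y$ be its orthogonal complement in $X_\perp$. For
small $\delta$ the set
\[
\{x+y:\ x\in U,\ y\in Y,\ |y|<\delta\},\qquad
U=\{x\in X_\fl:|x-c|<\delta\},
\]
is a slice for the action of $K$. Write $\|\Psi\|_Q=\|\Psi\|+\|Q\Psi\|$, and
let $Q^\fl$ be the supercharge of the model $\fl$. In the next lemma $u$ and
$u'$ are states of that model supported in $U$, such that $u\otimes\xi_c$ and
$u'\otimes\xi_c$ are $L$--invariant.

\begin{lemma}\label{red}
For small $\delta$ there are linear maps $\JJ_g:u\mapsto\JJ_gu\in\HH$ and a
smooth function $a:U\to\VV_\fl\otimes\C$ with the following properties as
$g\to\infty$.
\begin{itemize}
\item[(i)] We have $\|\JJ_gu\|_Q\le C\|u\|_Q$. Uniformly for bounded
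$\|u\|_Q$ and $\|u'\|_Q$,
\begin{align*}
\langle\JJ_gu',\JJ_gu\rangle&=\langle u',u\rangle+o(1),\\
\langle\JJ_gu',Q\JJ_gu\rangle&=\langle u',(Q^\fl+\Theta(a))u\rangle+o(1).
\end{align*}
\item[(ii)] If $\Psi\in\HH$ is supported in the orbit of the slice, there is
$u$ with $\|u\|_Q\le C\|\Psi\|_Q$ and
$\|\Psi-\JJ_gu\|\le Cg^{-1/2}\|\Psi\|_Q$.
\item[(iii)] For $z\in U\cap X_\fz$, the component of $a(z)$ in
$\VV_\fz\otimes\C$ is purely imaginary.
\end{itemize}
\end{lemma}

\begin{proof}
We restrict invariant functions to the slice and multiply them by the square
root of the Jacobian. For $v\in T$ there is a unique $\eta_v\in\fk_\perp$,
smooth in $(x,y)$, such that $v-[\eta_v,x+y]$ lies in $X_\fl\oplus Y$. For
$y=0$ this vector lies in $Y$. Gauge invariance gives
\[
\partial_v=\partial_{v-[\eta_v,x+y]}+s(\ad\eta_v)+\rho(\eta_v).
\]
Inserting this in \eqref{Q}, we obtain
\begin{equation}\label{split}
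Q=Q^\fl+g^{1/2}Q_x^\perp+R .
\end{equation}
The second term collects the $y$--derivatives, with coefficients frozen at
$y=0$, and the commutators $g[x^I,y^J]$. In the variable $\hat y=g^{1/2}y$
the operator $Q_x^\perp$ does not depend on $g$. It is linear in
$(\hat y,\nabla_{\hat y})$ and linear in the fermions of $\FF_\perp$, which
we call fast. The remainder $R$ has three kinds of terms:
\begin{itemize}
\item[(a)] the commutators $g[y^I,y^J]$, times a fermion;
\item[(b)] vector fields with coefficients $O(|y|)$, times a fast fermion;
\item[(c)] bounded matrices, namely the terms
$-i\Theta(\Gamma(v)\ve)(s(\ad\eta_v)+\rho(\eta_v))$ and terms linear in
$\Theta$ that come from the Jacobian.
\end{itemize}

{\it The fast ground state.}
Let $x\in U$ satisfy $V(x)=0$. Then $Q_x^\perp$ is the linearization of $Q$
at $x$, acting on functions on $X_\perp$ that are constant along
$[\fk_\perp,x]$. On $\fl^\perp$ define $\omega>0$ by
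$\omega^2=-\sum_I(\ad x^I)^2$. The quadratic part of \eqref{alg} gives
\[
(Q_x^\perp)^2=h_x-2iG(x^9),\qquad
h_x=-\Delta+|\omega\hat y|^2+2is(M(x)),
\]
where all operators act on the fast variables and $\hat y$ is taken
orthogonal to $[\fk_\perp,x]$. The oscillator $h_x$ has a simple ground
state. Since $Q_x^\perp$ is odd and commutes with $h_x$, it annihilates this
state.

At $x=c$ the ground state energy of $h_c$ is
\[
\tr_Y\omega-\tfrac12\tr_{\VV_\perp}\omega
=4\bigl(\tr_{\fp_\perp}\omega-\tr_{\fk_\perp}\omega\bigr).
\]
In a bulk block this is zero. In the other cases, comparing $\Sym^2\C^N$ with
$\Lambda^2\C^N$ in a basis of joint eigenvectors gives the value
$8\tr_{\C^N}|c^9|$. The lowest eigenvalue of $2i\rho(c^9)$ is
$-8\tr_{\C^N}|c^9|$, since there are sixteen flavors. Hence $h_c+2i\rho(c^9)$
is nonnegative on $L^2(Y)\otimes\FF_\perp\otimes E_\perp$. Its kernel is
spanned by a unit vector $\Omega_c$, which is a Gaussian times $\xi_c$.

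It follows that $(G+\rho)(c^9)\Omega_c=0$. The same holds at all nearby
points of $X_\fz$, and weights of a torus are locally constant. Hence
$\Omega_c$ is fixed by the torus $\mathbb T=\exp(\fz\cap\fk)$. It is then
fixed by the whole identity component of $L$. This is clear for the
semisimple factors. For a factor $\mathrm{SO}(2)$ it holds because
$\mathrm O(2)$ preserves the line $\C\Omega_c$.

The torus $\mathbb T$ acts trivially on $X_\fl$, $\FF_\fl$ and $E_\fl$. We
may therefore restrict the fast space to its $\mathbb T$--invariant part.
There $(Q_c^\perp)^2=h_c+2i\rho(c^9)$, so the graph norm of $Q_c^\perp$ is
equivalent to that of
\[
\mathcal N=(1+|\hat y|^2-\Delta_{\hat y})^{1/2}.
\]
The difference $Q_x^\perp-Q_c^\perp$ is $O(\delta)$ relative to $\mathcal N$.
So for all $x\in U$ the operator $Q_x^\perp$ has one simple eigenvalue near
zero, with a uniform gap. This eigenvalue is zero, because the spectrum of an
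odd operator is symmetric.

Let $\Pi_x$ be the projection onto the kernel, and let
$\Omega_x=\Pi_x\Omega_c/\|\Pi_x\Omega_c\|$. This vector is smooth in $x$, has
definite parity, and has a constant factor in $E_\perp$. Commuting
$Q_x^\perp$ with truncated powers of $1+|\hat y|^2$ shows inductively that
$\Omega_x$ and its $x$--derivatives are bounded in $H^1(Y)$ after
multiplication by any power of $|\hat y|$. If $V(x)=0$, then $\Omega_x$ is,
up to a phase, the ground state of $h_x$ times that constant factor.

With a radial cutoff $\theta$ supported in $|y|<\delta$ we define
\[
(\JJ_gu)(x,y)=\theta(y)\,g^{\dim Y/4}\,u(x)\otimes\Omega_x(g^{1/2}y).
\]

{\it Proof of} (i).
The cutoff produces errors smaller than any power of $1/g$. The terms (a) and
(c), and the $y$--derivatives in (b), are bounded on $\JJ_gu$ by $C\|u\|$.
The $x$--derivatives in (b) give at most $Cg^{-1/2}(\|\nabla u\|+\|u\|)$,
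which is at most $C\|u\|_Q$ by \eqref{basic}. This proves the bound.

In the matrix element of $Q$, all terms odd in the fast fermions drop out.
These include (b) and the terms with $\rho$. Moreover, $s(\ad\eta_v)$
contains no product of two fermions of $\FF_\fl$. The remaining terms from
(a), from (c) and from the $x$--derivative of $\Omega_x$ are therefore linear
in the fermions of $\FF_\fl$. They converge uniformly to a smooth limit
$\Theta(a(x))$.

{\it Proof of} (ii).
For $y\in Y$ we have
$\sum_{I<J}|[c^I,y^J]-[c^J,y^I]|^2=|\omega y|^2$. Hence $|y|^2\le CV$ on the
slice. We apply \eqref{basic} first to $\Psi$ and then to $|y|\Psi$, and
obtain
\[
\|\mathcal N\Psi\|+\||y|\nabla\Psi\|+g\||y|^2\Psi\|\le C\|\Psi\|_Q .
\]
So $\|R\Psi\|\le C\|\Psi\|_Q$, and \eqref{split} gives
\[
\|Q^\fl\Psi\|^2+g\|Q^\perp\Psi\|^2
+g^{1/2}\langle\Psi,\{Q^\fl,Q^\perp\}\Psi\rangle\le C\|\Psi\|_Q^2 .
\]
The anticommutator involves only the $x$--derivatives of $Q_x^\perp$. It is
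bounded relative to $\mathcal N$. It is also odd in the fast fermions, so its
compression by $\Pi$ vanishes. Its expectation is therefore at most
\[
C\|\mathcal N\Psi\|\,\|(1-\Pi)\Psi\|\le C\|\Psi\|_Q\|Q^\perp\Psi\|
\]
in modulus. We conclude that
\[
\|Q^\fl\Psi\|+g^{1/2}\|(1-\Pi)\Psi\|\le C\|\Psi\|_Q .
\]
The coefficient $u(x)$ of $\Omega_x$ in $\Psi(x,\cdot)$ has the required
properties.

{\it Proof of} (iii).
Choose an orthonormal basis of joint eigenvectors of $c$. If there is a wall,
choose it closed under complex conjugation. Let $\tau$ be transposition in
this basis. It reverses brackets, preserves $\fk$, $\fp$ and $\fl$, and fixes
$\fz$ pointwise.

Let $\mathcal T$ be an antiunitary operator which sends a function $f$ to
$\overline{f\circ\tau}$ and $\Theta(v)$ to $\Theta(\tau v)$. It reverses the
sign of \eqref{Q}, and of each term of \eqref{split} that does not involve
$\rho$. The function $a$ does not depend on the terms with $\rho$ or on the
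constant factor of $\Omega_x$, so we omit these. Fix the phase of
$\mathcal T$ on the fast space by $\mathcal T\Omega_c=\Omega_c$. Then
$\mathcal T\Omega_x=\Omega_{\tau x}$, and hence
$\tau\overline{a(x)}=-a(\tau x)$. This proves (iii).

For $z\in U\cap X_\fz$, write $\Omega_z$ as a positive Gaussian times
$\xi_z$. Then $\xi_z$ is fixed by $\mathcal T$, so
$\langle\xi_z,d\xi_z\rangle$ is real and hence zero. This is the parallel
frame of Step 1.
\end{proof}

\noindent{\it Step 3. The limit space.}
Fix a sequence $g_n\to\infty$. To avoid repeated passage to subsequences, we
take all limits along a fixed free ultrafilter. For any of our models, the
bounded sequences in $\HH$ modulo null sequences form a Hilbert space with
scalar product $\lim\langle\Psi'_n,\Psi_n\rangle$.

Let $Q_n$ be the supercharge at coupling $g_n$. Call $(\Psi_n)$ \emph{tame}
if the supports lie in a fixed ball and $\|\Psi_n\|+\|Q_n\Psi_n\|$ is
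bounded. This notion does not depend on $\ve$. Let $\HH_\infty$ be the closure
of the tame classes, and let $P$ be the projection onto it. On tame classes
define
\[
Q_\infty(\Psi_n)=P(Q_n\Psi_n).
\]
Pairing with a second tame sequence shows that $Q_\infty$ is well defined and
symmetric.

If $(f_n)$ is tame, then $\Psi_n=(Q_n\pm i)^{-1}f_n$ has bounded
$\||x|\Psi_n\|$, because $[Q_n,|x|]$ is bounded. Thus $(\theta_R\Psi_n)$ is
tame, and $(Q_\infty\pm i)(\theta_R\Psi_n)\to(f_n)$ as $R\to\infty$. So
$Q_\infty$ is essentially self-adjoint, and we pass to its closure. Its
resolvent is the sequence of the resolvents. In particular, every compactly
supported element of its domain has a tame representative.

Smooth invariant functions preserve tameness. They define a projection valued
measure on $X/K$, whose ranges we write as $\HH_\infty(\cdot)$. The operator
$Q_\infty$ does not enlarge supports. By \eqref{basic} the measure is carried
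by $\{V=0\}$, so
\[
\HH_\infty=\bigoplus_S\HH_\infty(S).
\]

\medskip
\noindent{\it Step 4. The interior of a stratum.}
In Step 6 we prove that every block has the following property.
\begin{itemize}
\item[(P)] The kernel is finite dimensional. For each $\kappa>0$ there is
$C_\kappa$ such that
\[
\dist(\Psi,\ker Q)^2\le\kappa\|\Psi\|^2+C_\kappa R^2\|Q\Psi\|^2
\]
whenever $\Psi$ is supported in $\{|x|\le R\}$ and $gR^3\ge1$.
\end{itemize}
This property passes to products of blocks, since the squares of the
supercharges add. It implies
\begin{equation}\label{origin}
\HH_\infty(\{0\})=\ker Q\subset\ker Q_\infty ,
\end{equation}
where an element of the kernel is identified with the sequence of its
dilates. Indeed, these sequences concentrate at the origin and are
annihilated by $Q_\infty$. Conversely, let $(\Psi_n)$ be tame and apply (P) to
$\theta_R\Psi_n$. The quantity $\lim_nR\|Q_n\theta_R\Psi_n\|$ is bounded by
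$CR$ plus a multiple of the norm of the limit on a shell $|x|\sim R$. It
tends to zero with $R$. Letting $\kappa\to0$ afterwards proves
\eqref{origin}.

Now let $S$ be a stratum whose blocks satisfy (P). We claim that
\begin{equation}\label{interior}
\HH_\infty(S)=L^2(S;\mathcal E),\qquad
Q_\infty=\Qf\ \text{ on }C_0^\infty(S;\mathcal E).
\end{equation}
Near $c\in\widetilde S$, Lemma \ref{red} identifies $\HH_\infty$ and its tame
classes with the $L$--invariant ones of the model $\fl$. Write $x=z+x'$ with
$z\in X_\fz$ and $x'\perp X_\fz$. Tame sequences of the model $\fl$ have
bounded $z$--gradient. A Fourier expansion in $z$ therefore shows that its
limit space is $L^2(X_\fz)\otimes\FF_\fz$ tensored with the limit space of
the product of its blocks. By \eqref{origin}, the part over $x'=0$ is
$L^2(X_\fz)\otimes\FF_\fz\otimes\KK_\fl$, and there $Q^\fl_\infty=\Qf$.

Since $\KK_\fl$ is even, only the $\fz$--component of $a(z)$ acts on this
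part in the limit. By Lemma \ref{red}(iii) it acts as an antisymmetric
operator. Both $Q_\infty$ and $\Qf$ are symmetric, so it acts as zero. This
proves \eqref{interior} near $c$.

It remains to compare the local identifications. A section
$f(z)\,\varphi\otimes\xi_z$ with $\varphi\in\FF_\fz\otimes\KK_\fl$ is
represented, up to a positive normalization factor and a null sequence, by
\begin{equation}\label{profile}
f(z)\,\varphi(g^{1/3}x')\,
\exp\bigl(-\tfrac g2\langle y_z,\omega y_z\rangle\bigr)\,\xi_z ,
\end{equation}
where $y_z$ is the component of $y$ orthogonal to $[\fk,z]$. This description
does not depend on the invariant complement $Y$ of $[\fk,z]$ used for the
slice. A change of $Y$ is effected by a gauge transformation $1+O(|y|)$. It
changes $x$ by $O(|y|^2)$ and $y_z$ by $O(|x'||y|+|y|^2)$. On the scales
$|y|\sim g^{-1/2}$ and $|x'|\sim g^{-1/3}$ these changes are negligible in
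norm. So the identifications agree, and \eqref{interior} follows. Formula
\eqref{profile} also shows that they respect the symmetries of the model and
the spectral projections of $J$.

\medskip
\noindent{\it Step 5. The wall.}
In the wall block of size $2m$, two strata consist of a single bulk cluster.
They are half-lines, and $\mathrm O(2m)$ exchanges them. Their fiber is
$(F^+\oplus F^-)\otimes\BB_m$. Here $F^\pm$ are the even and odd states of
the eight fermions that belong to the distance from the wall. They are
inequivalent irreducible representations of $\Spin(8)$ of dimension eight. In
Step 6 we also prove the following.
\begin{itemize}
\item[(B$_m$)] There is an orthogonal splitting
$\BB_m=\BB_m^+\oplus\BB_m^-$ such that the domain of $Q_\infty$ contains
every smooth compactly supported function $f$ on either closed half-line with
\begin{equation}\label{bc}
f(0)\in(F^+\otimes\BB_m^+)\oplus(F^-\otimes\BB_m^-).
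\end{equation}
\end{itemize}
At this stage the splitting may depend on the sequence $g_n$ and on the
ultrafilter.

Let $S$ be a stratum. Let $c$ be a boundary point of $\widetilde S$ at which
exactly one bulk cluster, of size $m$, has reached the wall, while all
clusters are still distinct. In the centralizer of $c$ this cluster gives a
wall block of size $2m$. Assume (B$_m$), and assume (P) for the blocks of all
strata near $c$.

Take a tame representative of a function satisfying \eqref{bc}, with small
support. Multiply it by a test function of the cluster positions and by cut
off kernel vectors of the other blocks. Average over $L$ and apply $\JJ_g$.
By Lemma \ref{red}(i) the result is tame.

We identify its limit. Over $S$, the two successive reductions use a linear
slice and a product of two oscillator ground states. So they give
\eqref{profile} again, up to the phase of $\Omega_z$, which is smooth up to
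the wall. Sums of the products just used are dense in $H^1$ among the
sections near $c$ that satisfy \eqref{bc}. By \eqref{interior} and symmetry,
$Q_\infty$ acts on them as $\Qf$. Hence the domain of $Q_\infty$ contains all
smooth sections supported near $c$ that satisfy \eqref{bc}.

Suppose that this holds at all such boundary points $c$. For the $j$th bulk
cluster let $\sigma_j$ be $+1$ on the space \eqref{bc} and $-1$ on its
orthogonal complement. It anticommutes with the eight fermions of the
distance of this cluster from the wall, and commutes with the others. Extend
sections to $X_\fz$ by requiring that reflection of this distance acts as
$\sigma_j$. This is compatible with $\Qf$.

The remaining boundary points lie in finitely many subspaces of codimension
at least two. Test functions that vanish near these are dense in
$H^1(X_\fz)$. So the sections found above form a core for a self-adjoint
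operator, and we obtain:
\begin{itemize}
\item[(F)] The space $\HH_\infty(S)$ reduces $Q_\infty$. On it $Q_\infty$ is
the operator $\Qf$ on $X_\fz$, restricted to the functions with the
reflection and permutation symmetries just described.
\end{itemize}
If no cluster can reach a wall, (F) follows from \eqref{interior} alone.

\medskip
\noindent{\it Step 6. Proof of} (P) {\it and} (B$_m$).
We use induction on $\dim\fu$, for all sequences $g_n$ at once. Blocks of
size one have $X=0$ and satisfy (P).

In a larger block, every stratum other than the origin involves only smaller
blocks, so \eqref{interior} holds for it. It is either one of the two
half-lines, or it has at least two clusters and dimension $d\ge8$. In the
second case the points $c$ of Step 5 are nonzero, so (F) holds by induction.

Take $g=1$, and let $A_j=\{2^j\le|x|\le2^{j+1}\}$ for $j\ge0$. We claim that
for $\Psi$ supported in $\{|x|\le R\}$,
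\begin{equation}\label{tail}
\|\Psi\|_{L^2(A_j)}\le C\mu_j,\qquad
\mu_j:=2^{-j/4}\|\Psi\|+(2^j/R)^{1/4}R\|Q\Psi\| .
\end{equation}
If this fails, there are states $\Psi_n$ for which the maximum of
$\|\Psi_n\|_{L^2(A_j)}/\mu_j$ tends to infinity. Let it be attained at $j_n$.
The ratio is at most $2^{j/4}$, so $j_n\to\infty$. Normalize by
$\|\Psi_n\|_{L^2(A_{j_n})}=1$. Then
\[
\|\Psi_n\|_{L^2(A_{j_n+i})}\le2^{|i|/4},\qquad
2^{j_n}\|Q\Psi_n\|\le\mu_{j_n}\to0 .
\]

Dilate $A_{j_n}$ to $A_0$. The coupling becomes $g_n=8^{j_n}$, and the
sequence becomes tame after multiplication by any radial cutoff supported
away from zero and infinity. Its limit is nonzero and solves $Q_\infty\Psi=0$
away from the origin. Its norm on the shell $|x|\sim2^i$ is $O(2^{|i|/4})$
for all $i\in\mathbb Z$.

On a half-line a solution is constant. Its norm on the shells then grows like
$2^{i/2}$, so the constant is zero. On a stratum of dimension $d\ge8$, (F)
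extends the solution to a harmonic function on $\R^d\setminus\{0\}$. It is
$O(|z|^{-d/2-1/4})$ near zero, and $d/2+1/4<d-2$, so the singularity is
removable. It also tends to zero at infinity, so it vanishes. This
contradiction proves \eqref{tail}.

Summing \eqref{tail} over the shells gives
\[
\|\Psi\|_{L^2(|x|>r)}\le C\bigl(r^{-1/4}\|\Psi\|+R\|Q\Psi\|\bigr).
\]
Consider unit vectors supported in balls of radii $R_n\ge1$ with
$R_n\|Q\Psi_n\|\to0$. By this bound, \eqref{basic} and Rellich's theorem, a
subsequence converges in norm to an element of the kernel. This proves the
inequality in (P) for $g=1$, and dilation gives it for all $g$. The kernel is
finite dimensional, since otherwise we could apply the same statement to
cutoffs, at sufficiently large radii, of an orthonormal sequence in it.

Finally, consider the wall block of size $2m$. By \eqref{origin} and (F), all
strata other than the half-lines reduce $Q_\infty$. Hence so does the sum of
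the two half-lines. The operator $\chi_*$ of \eqref{chi} commutes with $Q$.
It has $\xi_z$ as an eigenvector, with opposite eigenvalues on the two
half-lines. So each half-line reduces $Q_\infty$.

On a half-line, $Q_\infty$ is thus a self-adjoint extension of
$-i\lambda\,d/dr$, where the Clifford generator $\lambda$ exchanges $F^+$ and
$F^-$. Its domain consists of the $H^1$ functions whose boundary value lies in
a subspace that is maximal isotropic for
$\langle\cdot,\lambda\,\cdot\rangle$. This subspace is $\Spin(8)$--invariant,
because tameness is. By Proposition \ref{inv} and Schur's lemma it has the
form \eqref{bc}. Isotropy says that $\BB_m^+\perp\BB_m^-$, and maximality says
that they span $\BB_m$. The splitting is the same on both half-lines, by
$\mathrm O(2m)$ symmetry. This proves (B$_m$) and completes the induction.

\medskip
\noindent{\it Step 7. The index.}
We return to the model $\fu(N)$, for which (F) now holds on every stratum. We
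use the same sequence $g_n$ for all $N$ and put $\nu_m^\pm=\dim\BB_m^\pm$.

The matrix $Q_w-Q$ is linear in $x$ and in $\Theta$. As in Step 4, only its
$\fz$--component acts on $\HH_\infty(S)$. Let $Q_{w,\infty}$ be the resulting
direct sum of deformed free supercharges.

Fix an eigenspace of $J$. On it $Q_{w,\infty}^2$ is a harmonic oscillator
plus a constant matrix, so its spectrum is discrete. Let $(f_n)$ be any
bounded sequence in this eigenspace, and put $\Psi_n=(Q_{w,n}\pm i)^{-1}f_n$.
By \eqref{confine}, $\|Q_n\Psi_n\|$ and $\||x|\Psi_n\|$ are bounded. So
$(\Psi_n)\in\HH_\infty$, and pairing with tame classes gives
\[
(\Psi_n)=(Q_{w,\infty}\pm i)^{-1}P(f_n).
\]
By the Stone--Weierstrass theorem, the same relation holds for every
continuous function of the operators that vanishes at infinity.

Choose a small symmetric interval containing no nonzero eigenvalue of
$Q_{w,\infty}$ in its closure. Along the ultrafilter, the spectral subspace of
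$Q_{w,n}$ for this interval is then isomorphic to $\ker Q_{w,\infty}$ as a
graded representation of $\Spin(16)$. Nonzero eigenvalues do not contribute
to the index. Hence $I_N$ is the graded character of $\ker Q_{w,\infty}$.

Before permutation symmetry is imposed, this kernel is a tensor product over
the clusters. By part (ii) of the Appendix, a wall cluster of size $n$
contributes
\[
\frac{t^3}{(1-t)^3(1-t^3)}\,\KK_n .
\]
A bulk cluster has the same factor for its motion parallel to the wall. In
the normal direction its zero modes are an even Gaussian times eight
fermionic states. Four of these lie in $F^+$ and contribute $t^{-3}+3t$. The
other four lie in $F^-$ and contribute $-(3t^{-1}+t^3)$. With \eqref{bc}, a
bulk cluster of size $m$ therefore contributes $b_m$.

Strata with two or more wall clusters thus contribute $O(t^6)$. For the other
strata $L$ is connected. Given the sizes of the clusters, there are two
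strata if there is no wall cluster, distinguished by the sign of the Pfaffian
of $\phi$, and one stratum otherwise.

It remains to find the statistics of the bulk clusters. An exchange of two
equal bulk clusters acts on $\FF_\fl$ by the graded permutation, and on the
parallel section $\xi$ by a sign. To determine the sign, place all clusters
in the span of the last three directions of $\R^9$. Let the two clusters be
antipodal points of a small two-sphere, and keep the others fixed. Dividing
by the exchange, the lines $\C\xi_z$ give a flat line bundle on $\R P^2$
whose holonomy is the sign in question.

For these configurations $M(z)$ commutes with $\Gamma^7\Gamma^8\Gamma^9$ and
with $\Spin(6)=\mathrm{SU}(4)$. So $\VV_\perp=\C^4\otimes\mathcal W$, and
$M(z)$ acts on $\mathcal W$ alone. Its ground state line is the fourth power
of the determinant line of a spectral subspace of $\mathcal W$. In the same
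way the factor in $E_\perp$ is an eighth power. Since
$H^2(\R P^2;\mathbb Z)=\mathbb Z_2$, the bundle is topologically trivial, and
therefore the sign is $+1$.

The bulk clusters thus generate a graded symmetric algebra. Summing over the
strata gives the formula of Proposition \ref{strong}. \qed

\subsection{Proof of Proposition \ref{weak}}

{\it The vacua.}
By \eqref{Hprime}, $Q_w^2+2J$ is a Schr\"odinger operator whose matrix
potential is an affine function of $gx$. Its scalar potential is
\[
|\nabla f|^2+\sum_{I\le6}|x^I|^2+g^2\sum_{I\le6,\ I<I'}|[x^I,x^{I'}]|^2,
\qquad f=gW_4-\tfrac32|Z_4|^2-|\phi|^2 .
\]
Substituting $(x^7,x^8,\phi)=-g^{-1}(\sqrt6\,T_1,\sqrt6\,T_2,3T_3)$ gives
\[
f=18g^{-2}\Bigl(\langle T_3,[T_1,T_2]\rangle-\tfrac12\sum_i|T_i|^2\Bigr).
\]
So the potential vanishes exactly when $x^1=\dots=x^6=0$ and
$[T_1,T_2]=T_3$ holds cyclically.

The real matrices $iT_1,iT_2,T_3$ then define a representation of
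$\mathfrak{sl}_2(\R)$ on $\R^N$, with the first two symmetric and the third
antisymmetric. Up to $\mathrm O(N)$ these are classified by the partitions of
$N$, as in \cite{MNS}. Let $r_n$ be the number of parts of size $n$. The
stabilizer in $\mathrm{SO}(N)$ is
$K_0=\mathrm{SO}(N)\cap\prod_n\mathrm O(r_n)$. A partition gives two orbits
of $\mathrm{SO}(N)$ if all its parts are even, and one orbit otherwise.

Consider an irreducible summand of spin $j$ in $\fu\otimes\C$, tensored with
$\C^3$. On its components of total spin $j+1$, $j$ and $j-1$, the Hessian of
the expression in parentheses has the eigenvalues $-(j+1)$, $0$ and $j$. The
null space consists of the gauge directions. This remains true on restriction
to $\fp^2\oplus\fk$, which is the fixed space of an involution preserving the
Hessian. So the potential vanishes nondegenerately transverse to each orbit.

For $|x|\ge C/g$ with $C$ large, \eqref{confine} bounds the operator below by
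a positive multiple of $g^{-2}$. For $|x|\le 2C/g$ the matrix potential is
bounded, and the scalar potential is at least a constant times the squared
distance from the vacua.

These are the hypotheses of the harmonic approximation \cite{Sim}, which we
apply on a slice to each orbit as in \cite[Section 4.2]{EHS}. As $g\to0$, the
eigenvalues of $Q_w^2+2J$ converge, with multiplicities and in each symmetry
sector, to those of the quadratic operators at the vacua. These act on
$K_0$--invariant functions on $X/[\fk,x_0]$, where $x_0$ is the vacuum. Since
nonzero eigenvalues of $Q_w^2$ cancel in the index, $I_N$ is the sum over the
orbits of the $K_0$--invariant indices of the linearized supercharges.

\medskip
{\it The index at a vacuum.}
Let $f_2$ be the quadratic part at $x_0$ of $g\sum_aW_a+w$. By \eqref{D}, the
linearization of $D_w$ is $e^{-f_2}D_0e^{f_2}$ plus a term linear in
$Z_1,Z_2,Z_3$.

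On the variable $Z_a$, the form $f_2$ is given by the Hermitian operator
$m_a-ig\ad\phi_0$, where $m=(1,1,1,-3)$. This operator annihilates the vacuum
value $Z^0$ of $Z_4$. We add the corresponding gauge generator to $J$. This
does not change $J$ on invariant states, and the new generator fixes $x_0$.
The weight of a linear coordinate is now the eigenvalue of this Hermitian
operator.

Put $p=t^3$. We use the same letter for a representation of $K_0$ and $J$ and
for its character, and we complexify $\fp$ and $\fk$. Then
\[
\C^N=\sum_nR_n\bigl(p^{-(n-1)/2}+\dots+p^{(n-1)/2}\bigr),\qquad
\fp=\Sym^2\C^N,\qquad\fk=\Lambda^2\C^N,
\]
where $R_n$ is the vector representation of $\mathrm O(r_n)$. The linearized
problem is a product of three problems.

\begin{itemize}
\item[(1)] The coordinates of $Z_1,Z_2,Z_3$ have character $3t\fp$. All their
weights lie in $1+\frac32\mathbb Z$ and are nonzero. We may therefore scale
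the linear term to zero through operators that are Fredholm on each
eigenspace of $J$. By the Appendix the index is $\det(1-t\fp)^{-3}$, expanded
in increasing powers of $t$.

\item[(2)] Let $\mathcal O=[\fk\otimes\C,Z^0]$. On its orthogonal complement
in the variable $Z_4$, the form $f_2$ is nondegenerate. The coordinates there
have character $p^{-1}\fp-\mathcal O^*$, and the index is the reciprocal of
the corresponding determinant.

\item[(3)] The remaining variables form the real vector space
$\mathcal Y=(\fk\oplus\mathcal O)/[\fk,x_0]$, with $\fk$ real. A complex
linear function on $\mathcal O$ that vanishes on the real gauge directions is
zero. Hence $D_0$ embeds $\mathcal Y^*\otimes\C$ into the space
$\fk+\mathcal O$ of creation operators. A complement has character
$\fk-\fk_0-\mathcal O^*$, where $\fk_0$ is the Lie algebra of $K_0$. So the
complex is the exterior algebra of this complement, tensored with the de Rham
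complex of $\mathcal Y$ deformed by $f_2$.
\end{itemize}

The deformed de Rham complex in (3) has one zero mode, a Gaussian times the
volume form of a maximal negative subspace of $f_2$ \cite{Wit}. The nonzero
weights of $J$ give complex representations of $K_0$, which affect neither
the parity nor the character of this form. In weight zero, $f_2$ is negative
definite on $\fk$ and vanishes on $\mathcal O$. So the weight zero part of
$\fk$ is maximal negative there. The zero mode therefore has the parity and
the character of the top exterior power of $\fk$.

Including the remaining fermions and the signs from part (ii) of the
Appendix, the index before taking invariants is
\begin{equation}\label{local}
(-1)^{\dim\fp}\,p^{-\dim\fk}\,
\frac{\det(1-t^2\fk)^3}
{\det(1-t\fp)^3\,\det\bigl(1-(p^{-1}\fp-\fk+\fk_0)\bigr)}\;E_N .
\end{equation}
Determinants of virtual representations are understood as quotients.

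To simplify \eqref{local}, define
\[
\fa=\sum_n\Sym^2R_n\sum_{j=0}^{n-1}p^j
+\sum_{n<n'}R_nR_{n'}\sum_{j=(n'-n)/2}^{(n'+n)/2-1}p^j ,
\]
and define $\fb$ in the same way with $\Lambda^2R_n$ in place of $\Sym^2R_n$.
Telescoping the sums of weights gives
\begin{equation}\label{ab}
\fp-p^{-1}\fk=\fa-p^{-1}\fb^*,\qquad p^{-1}\fp-\fk=p^{-1}\fa^*-\fb .
\end{equation}
The weight zero part of $\fb$ is $\fk_0$. Put $\fb'=\fb-\fk_0$.

We use \eqref{ab} in \eqref{local}, and apply the identity
$\det(1-A)=\det(-A)\det(1-A^*)$ to $t^2\fk$, $t^{-2}\fb^*$ and $p^{-1}\fa^*$.
At $t=1$ we have $\fa-\fb=\fp-\fk$, and $\mathrm{SO}(N)$ acts on $\fp$ and
$\fk$ with determinant one. So all signs and all characters of $K_0$ in the
prefactor cancel. The remaining power of $p$ is
\[
\dim\fk+\sum_\fa(j+1)-\sum_\fb(3j+2),
\]
where the sums run over the weights $p^j$ with multiplicity. Differentiating
\eqref{ab} at $p=1$ gives $\dim\fk=\sum_\fa j+\sum_\fb(j+1)$. The power is
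therefore
\[
\sum_\fa(2j+1)-\sum_\fb(2j+1)=\sum_nr_nn^2 .
\]

Let $o$ be the number of odd parts, and let $\C^N_+$ be the part of $\C^N$ of
positive weight. Filling the negative modes of $\chi$ gives
\[
E_N=p^{\,o-\sum r_nn^2}\,(\mathbf{128}+\mathbf{128}')^{o}\,
\Lambda(\C^N_+\otimes\mathbf{16}).
\]
So \eqref{local} equals
\begin{equation}\label{final}
t^{3o}(\mathbf{128}+\mathbf{128}')^{o}\,\Lambda(\C^N_+\otimes\mathbf{16})\,
\frac{\det(1-t^2\fb)^3\det(1-\fb')}{\det(1-t\fa)^3\det(1-t^3\fa)} .
\end{equation}
The exterior algebra and each determinant equal $1$ plus positive powers of
$t$.

\medskip
{\it The terms up to order $t^3$.}
A partition with $o\ge2$ contributes $O(t^6)$. A partition with $o=1$
contributes $t^3(\mathbf{128}+\mathbf{128}')+O(t^4)$.

Let $o=0$, so that $K_0=\prod\mathrm O(r_n)$. The numerator of the fraction
in \eqref{final} gives no invariants up to order $t^3$. Indeed, there are
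none in $\Lambda^2R_n$, in $\Lambda^2R_n\otimes\Sym^2R_{n'}$, or in
$R_n\otimes R_{n'}$ for $n\ne n'$. For each $n$ with $r_n>0$ there remain
three sources of invariants.
\begin{itemize}
\item The term $t^3\Sym^2R_n$ in $t^3\fa$ gives one invariant of order $t^3$.
\item The space $\Lambda^2(t^{3/2}R_n\otimes\mathbf{16})$ gives one copy of
$\mathbf{120}$ of order $t^3$.
\item The factor $\det(1-t\fa)^{-3}$ gives the $\mathrm O(r_n)$--invariant
polynomials in three symmetric $r_n\times r_n$ matrices, graded by degree.
\end{itemize}

In degree at most three, the invariants of the last kind restrict
isomorphically to the symmetric polynomials in the $r_n$ diagonal entries,
each a point of $\C^3$. To see this, polarize and note that the invariants
are spanned by products of traces. For symmetric matrices
$\tr ABC=\tr ACB$. So in degree three there are five such products, indexed
by the set partitions of three elements. Their restrictions to diagonal
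matrices are independent if $r_n\ge3$. If $r_n=2$ they satisfy one relation,
and by the Cayley--Hamilton theorem it holds for all symmetric matrices. The
case $r_n=1$ and the lower degrees are immediate.

Define $h_r(t)$ by $\sum_rh_rq^r=\Exp(q(1-t)^{-3})$. The two orbits of a
partition with $o=0$ together contribute
\[
2\prod_nh_{r_n}(t)+2t^3(1+\mathbf{120})\cdot\#\{n:r_n>0\}+O(t^4).
\]
Choosing a partition together with one of its part sizes $n$ is the same as
adding a part $n$ to an arbitrary partition. Summation over all partitions
therefore gives, up to $O(t^4)$,
\[
\Exp\Bigl(\sum_m\frac{q^{2m}}{(1-t)^3}\Bigr)
\Bigl(2+2t^3\sum_mq^{2m}+t^3\sum_n\mathcal R_nq^n\Bigr).
\]
This is the formula of Proposition \ref{weak}. \qed

\section*{Appendix}

{\bf (i)} Put $\zeta=\frac12(\ve_1-i\ve_2)$, so that
$\Gamma^{2a}\zeta=i\Gamma^{2a-1}\zeta$. Let $e$ and $e'$ run over orthonormal
bases of $\fp$ and $\fk$. The operators
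\[
\psi_{a,e}^\dagger=\Theta(\Gamma^{2a-1}\zeta\otimes e),\qquad
\psi_{0,e'}^\dagger=\Theta(\zeta\otimes e')
\]
are canonical creation operators. The remaining fermions come from
$\R^6\otimes\fk$, where $\R^6$ is the orthogonal complement of $\ve_1,\ve_2$
in $S^+$.

Let $W=\sum_aW_a$ with $W_a=-\langle\phi,[x^{2a-1},x^{2a}]\rangle$. Replacing
$\ve$ by $\zeta$ in \eqref{Q} gives
\begin{equation}\label{D}
D=e^{-gW}D_0e^{gW}
+g\sum_{a<b}\Theta\bigl(\Gamma^{2a-1}\Gamma^{2b-1}\zeta\otimes[Z_a,Z_b]\bigr),
\end{equation}
where
\[
D_0=-2i\sum_{a,e}\psi_{a,e}^\dagger\frac{\partial}{\partial\bar Z_{a,e}}
-i\sum_{e'}\psi_{0,e'}^\dagger\frac{\partial}{\partial\phi_{e'}} .
\]
The last sum in \eqref{D} involves only the fermions from $\R^6\otimes\fk$.
By \eqref{alg} we have $D^2=0$.

Let $\ell_a$ be the orbital part of $J_a$, and put
$n_a=\sum(\psi_a^\dagger\psi_a-\frac12)$ for $a=0,\dots,4$, summed over the
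basis. For $w=\frac12\sum_am_a|Z_a|^2+\frac12m_0|\phi|^2$, the deformation
replaces $gW$ by $gW+w$ in \eqref{D}. Since
$\nabla W\cdot\nabla w=\sum_a(2m_a+m_0)W_a$, we obtain
\begin{equation}\label{square}
Q_w^2=H+|\nabla w|^2+\sum_{a=1}^4m_a(4n_a-2\ell_a+4gW_a)+m_0(2n_0+2gW).
\end{equation}

Let $\mathbf e_a$ be the standard basis of $\R^4$, and let
$\mathbf s=(\frac12,\frac12,\frac12,\frac12)$. Under $(J_1,\dots,J_4)$, the
operators $D$ and $\psi_0^\dagger$ have weight $\mathbf s$, and
$\psi_a^\dagger$ has weight $\mathbf s-\mathbf e_a$. The weights of the
remaining fermions are the permutations of
$(\frac12,\frac12,-\frac12,-\frac12)$.

\medskip
\noindent{\bf (ii)} For one complex coordinate $z$ of $J$--weight $m\ne0$,
consider the operator $-i\psi^\dagger(2\partial_{\bar z}+mz)$. If $m>0$, its
zero modes are $z^ke^{-m|z|^2/2}$. If $m<0$, they are
$\psi^\dagger\bar z^ke^{m|z|^2/2}$. Relative to the empty state, their graded
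character is in both cases the expansion of $(1-t^m)^{-1}$ in increasing
powers of $t$. For a real coordinate and $m_0<0$, the only zero mode of
$-i\psi_0^\dagger(\partial_\phi+m_0\phi)$ is $\psi_0^\dagger e^{m_0\phi^2/2}$.

For each basis vector of $\fp$, the empty state of its four modes has weight
$-\mathbf s$. It is therefore odd and has $J=0$. So a free particle in $\R^8$
with the deformation \eqref{w} has index
\[
-\frac1{(1-t)^3(1-t^{-3})}=\frac{t^3}{(1-t)^3(1-t^3)} .
\]

For each basis vector of $\fk$, the eight states with $\psi_0$ occupied have
the weights $\mathbf e_a$, which are even, and $\mathbf s-\mathbf e_a$, which
are odd. Their graded character is
\[
(t^{-3}+3t)-(3t^{-1}+t^3)=t^{-3}(1-t^2)^3 .
\]
For all of $\fk$, the states with every $\psi_0$ occupied thus have the
equivariant graded character $t^{-3\dim\fk}\det(1-t^2\fk)^3$.

\end{document}
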